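\documentclass[12pt,reqno]{article}
\usepackage{amsfonts,amsthm,amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\M}{\mathcal M}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\one}{\mathbf 1}

\begin{document}
\title{Effective Uniqueness of the Measure of Maximal Entropy for the
Teichm\"uller Flow on Affine Invariant Submanifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

A translation surface is a closed Riemann surface, here of genus at least two, together with a non-zero holomorphic differential $\omega$. The surfaces of area one with prescribed orders of zeros form a \emph{stratum}. The group $G=SL(2,\R)$ acts on each stratum through its linear action on the pair $(\Re\omega,\Im\omega)$. The \emph{Teichm\"uller flow} is the action of the matrices $g_t={\rm diag}(e^t,e^{-t})$. The rotation $k_\theta\in K=SO(2)$ multiplies $\omega$ by $e^{i\theta}$.

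By the theorems of Eskin, Mirzakhani and Mohammadi \cite{EM}, \cite{EMM}, the closure $\M$ of any $G$-orbit is an \emph{affine invariant submanifold}. That is, the cone $\R_+\M$ is given in period coordinates by linear equations with real coefficients, and $\M$ is the support of an ergodic $G$-invariant probability measure $m$ that comes from Lebesgue measure in these coordinates. We fix $\M$ and put
$$d=\dim_{\mathbb C}\R_+\M .$$
The basic example is a connected component of a stratum in genus $g$ with $r$ zeros. In this case $m$ is the Masur--Veech measure and $d=2g-1+r$. Further examples are closed orbits and loci of orientation covers of quadratic differentials.

By an \emph{invariant measure} we mean a $\{g_t\}$-invariant Borel probability measure $\mu$, and $h(\mu)$ denotes its entropy. For components of strata, Veech \cite{V} computed that $h(m)=d$, and Bufetov and Gurevich \cite{BG} proved that $m$ is the only measure of maximal entropy. Hamenst\"adt \cite{H1} extended their theorem to strata of quadratic differentials. In the 2025 version of \cite{H1} she states the expectation that it holds on every $\M$, and notes that her methods do not apply in this generality. (For a coding of an $m$-conull part of $\M$, see \cite{H2}.)

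We confirm this expectation in an optimal quantitative form, and we also describe the measures whose entropy is within $1$ of the maximum. Let
$$\bar\mu=\frac1{2\pi}\int_0^{2\pi}(k_\theta)_*\mu\,d\theta$$
be the \emph{rotation average} of $\mu$. For a Borel function $\phi$ and $0<\alpha\le1$ put $\mu(\phi)=\int\phi\,d\mu$ and
$$\|\phi\|_{(\alpha)}=\sup|\phi|+\sup_{x,\ \theta\ne0}\frac{|\phi(k_\theta x)-\phi(x)|}{|\theta|^\alpha}.$$
This norm imposes no regularity transverse to the circles $Kx$.

\begin{theorem}\label{main}
Let $\M$ be an affine invariant submanifold. Then $h(m)=d$, and $h(\mu)\le d$ for every invariant measure $\mu$ on $\M$. Moreover:

{\rm(i)} There is $C=C(\M,\alpha)$ such that for all invariant $\mu$ and all Borel $\phi$ with $\|\phi\|_{(\alpha)}<\infty$,
$$|\mu(\phi)-m(\phi)|\le C\|\phi\|_{(\alpha)}\sqrt{d-h(\mu)}.$$
In particular, $m$ is the only measure of maximal entropy on $\M$, and in the total variation norm
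$$\|\bar\mu-m\|\le C\sqrt{d-h(\mu)}.$$

{\rm(ii)} If $\mu$ is ergodic and $h(\mu)>d-1$, then $\bar\mu$ is absolutely continuous with respect to $m$.

{\rm(iii)} For every $\varepsilon>0$ there is a compact set $L\subset\M$ such that $\mu(\M\setminus L)\le d-h(\mu)+\varepsilon$ for all invariant $\mu$.

{\rm(iv)} The square root in {\rm(i)} is optimal for every $\M$: there are $c>0$ and invariant measures $\mu_j\ne m$ with $h(\mu_j)\to d$ and $\|\bar\mu_j-m\|\ge c\sqrt{d-h(\mu_j)}$.
\end{theorem}

By (ii), any rotation-invariant property of $m$-almost all surfaces holds almost surely for every ergodic measure of entropy above $d-1$. This threshold cannot be lowered in general. Indeed, the stratum in genus three with four simple zeros has $d=9$, and its hyperelliptic locus is an affine invariant submanifold of dimension $8$. The affine measure of this locus is ergodic, rotation-invariant and singular, and its entropy is $d-1$.

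To our knowledge, the inequalities in (i) and statements (ii) and (iv) are new even for strata. Their closest predecessors concern other systems. Inequalities of type (i), for H\"older test functions, go back to Einsiedler and Polo (see \cite{RS} for the history) and to Kadyrov \cite{Kad}. R\"uhr and Sarig \cite{RS} proved them, together with the optimality of the square root, for strongly positively recurrent Markov shifts. Statement (ii) is modelled on the theorem of Ledrappier and Lindenstrauss \cite{LL} on projections of measures invariant under the geodesic flow of a surface, which corresponds to $d=2$. Statement (iii) was known for the modular surface \cite{ELMV}. For strata, the exponent $d-1$ appears in the count of closed orbits outside a compact set \cite{EMR}.

The proof uses no coding of the Teichm\"uller flow and falls into two parts. Section \ref{actions} treats a general action of $G$ with the spectral property that Avila and Gou\"ezel \cite{AG} established for $(\M,m)$. Its result, Theorem \ref{abstract}, estimates exponential moments of ergodic integrals with respect to $m$. Sections \ref{bowen} and \ref{entropy} relate these moments to entropy and derive Theorem \ref{main}. A route from a spectral gap through large deviations to effective uniqueness was taken in homogeneous dynamics by Khayutin \cite{Kh}; see also Kim and Mor \cite{KM}.

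The point of this division is that the directions transverse to the $G$-orbits enter only through one fact: a Bowen set of length $t$ with both ends in a compact set has volume of order $e^{-dt}$. No rate of contraction in these directions is needed. Everything else takes place in $L^2(m)$, which is why the test functions may be so irregular.

\section{Actions of $SL(2,\R)$}\label{actions}

In this section $G$ acts continuously on a locally compact separable metrizable space $X$ and preserves an ergodic probability measure $m$. We write $\|\cdot\|_p$ for $L^p$ norms, $L^2_0$ for the functions of mean zero in $L^2(m)$, and $dg$ or $|\cdot|$ for Haar measure. The letter $C$ denotes constants that may change from line to line. With $\|g\|$ the operator norm, put
$$u_s=\begin{pmatrix}1&s\\0&1\end{pmatrix},\qquad
\check u_s=\begin{pmatrix}1&0\\s&1\end{pmatrix},\qquad
B=B^{-1}=\{g\in G:\|g\|\le e\}.$$
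The Casimir operator acts on the $K$-invariant functions in $L^2(m)$ as the hyperbolic Laplacian along the orbits. We assume the following.

\medskip
(S) \emph{For every $\varepsilon>0$, the spectrum of this Laplacian in $[0,\frac14-\varepsilon]$ consists of finitely many eigenvalues of finite multiplicity.}
\medskip

The Main Theorem of \cite{AG} states that (S) holds for every $(\M,m)$.

Let $A_tf(x)=\int_K\int_Kf(kg_tk'x)\,dk\,dk'$. This operator vanishes on the orthogonal complement of the $K$-invariant functions. On the latter it is the function of the Laplacian whose value at $(1-z^2)/4$, $z\in[0,1]\cup i\R$, is the spherical function
\begin{equation}\label{spher}
\varphi_z(t)=\frac1{2\pi}\int_0^{2\pi}(e^{2t}\cos^2\theta+e^{-2t}\sin^2\theta)^{(z-1)/2}\,d\theta .
\end{equation}
For $0<\beta<1$ and $\Re z\le1-\beta$ one has the standard bound $|\varphi_z(t)|\le\varphi_{1-\beta}(t)\le C_\beta e^{-\beta|t|}$. Hence (S) gives, for every $\beta\in(0,1)$, an orthogonal projection $\Pi_\beta$ of finite rank that commutes with all $A_t$ and satisfies
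\begin{equation}\label{ess}
\|A_t(1-\Pi_\beta)\|\le C_\beta e^{-\beta|t|}.
\end{equation}
For small $\beta$ one can take the projection onto the constants, so $A_t$ decays exponentially on $L^2_0$.

\subsection{Exponential moments}

For a bounded real Borel function $\phi$ set
$$S_t\phi=\int_0^t\phi\circ g_s\,ds,\qquad
\Lambda(\phi)=\limsup_{t\to\infty}\frac1t\log m(e^{S_t\phi}),$$
$$[\phi]_\alpha=\sup|\phi|+\sup_{\theta\ne0}|\theta|^{-\alpha}\|\phi\circ k_\theta-\phi\|_2 .$$
The upper limit does not change if $t$ runs over the multiples of a number $\ell>0$. The function $S_{n\ell}\phi$ is the average over $s\in[0,\ell]$ of $\ell\sum_{j=0}^{n-1}\phi\circ g_{j\ell+s}$, so Jensen's inequality gives
\begin{equation}\label{discr}
\Lambda(\phi)\le\limsup_{n\to\infty}\frac1{n\ell}\log m\Big(\exp\Big(\ell\sum_{j=0}^{n-1}\phi\circ g_{j\ell}\Big)\Big).
\end{equation}

\begin{theorem}\label{abstract}
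Assume {\rm(S)}.

{\rm(a)} For every $\alpha\in(0,1]$ there is $C$ such that $\Lambda(\phi)\le m(\phi)+C[\phi]_\alpha^2$ for all bounded $\phi$.

{\rm(b)} If $\phi\in L^2_0$ is bounded, $K$-invariant and non-zero, then there is $c>0$ such that $\max\{\Lambda(s\phi),\Lambda(-s\phi)\}\ge cs^2$ for all small $s$.

{\rm(c)} For every $\varepsilon>0$ there is $\eta>0$ such that $\Lambda(\one_E)\le\varepsilon$ for every open set $E$ with $m(BE)\le\eta$.

{\rm(d)} Let $\mu$ be an ergodic invariant measure. Suppose that for some $\delta<1$,
\begin{equation}\label{defect}
\mu(\phi)\le\delta+\Lambda(\phi)\quad\text{for all bounded continuous }\phi .
\end{equation}
Then $\bar\mu\ll m$.
\end{theorem}

Here is the plan of the proof. In Subsection \ref{smooth} we show that averaging along the flow turns regularity along $K$ into regularity along $G$, in the $L^2$ sense. In Subsection \ref{walk} we estimate exponential moments of such functions along a random walk with a spectral gap, adding one scale at a time. Products of positive matrices follow orbits of the flow, and this yields (a) and (b) in Subsection \ref{ab}. For (c) we use a walk with long steps and the full strength of \eqref{ess} (Subsection \ref{small}). Finally, in Subsection \ref{ac}, we find a part of $\mu$ whose smoothing along $G$ at scale $r$ has density $O(r^{-\beta})$ with $\beta<1$. Together with Subsection \ref{smooth} this gives (d).

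\subsection{Smoothing by the flow}\label{smooth}

The next lemma is a version, for unitary representations, of velocity averaging \cite{GLPS}.

\begin{lemma}\label{veloc}
If $\phi\in L^2(m)$ and $\phi\circ k_\theta=e^{in\theta}\phi$ for all $\theta$, then
\begin{equation}\label{half}
\|(S_1\phi)\circ g-S_1\phi\|_2^2\le C(1+|n|)\,\|g-I\|\,\|\phi\|_2^2,\qquad g\in G.
\end{equation}
For every bounded $\phi$,
\begin{equation}\label{quarter}
\|(S_1\phi)\circ g-S_1\phi\|_2\le C[\phi]_\alpha\|g-I\|^{\alpha/4},\qquad g\in G.
\end{equation}
\end{lemma}

\begin{proof}
We may assume that $g$ is close to $I$. Then $g=\check u_ag_tu_b$ with $a,t,b=O(\|g-I\|)$, and it suffices to prove \eqref{half} for each factor. For $g_t$ it is obvious, and $\check u_s$ is treated in the same way as $u_s$. Let $\|\phi\|_2=1$ and $c(g)=\langle\phi\circ g,\phi\rangle$. Then $|c|\le1$ and $c(k_\theta gk_{\theta'})=e^{in(\theta+\theta')}c(g)$; in particular $c(g_{-t})=c(g_t)$. We have
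$$\|(S_1\phi)\circ u_s-S_1\phi\|_2^2=2\Re\int_0^1\!\!\int_0^1\big(c(g_{t-t'})-c(g_tu_sg_{-t'})\big)\,dt\,dt'.$$
Put $z=t-t'$ and $q=\frac12se^{t+t'}$. The matrix $g_tu_sg_{-t'}$ acts on $\mathbb C$ by
$$\zeta\mapsto(\cosh z-iq)\zeta+(\sinh z+iq)\bar\zeta .$$
It therefore equals $k_\theta g_rk_{\theta'}$, where $r\ge0$, $\sinh^2r=\sinh^2z+q^2$ and $|e^{i(\theta+\theta')}-1|\le|q|$. So $|c(g_tu_sg_{-t'})-c(g_r)|\le|nq|$.

Fix $t+t'$. Then $q$ is fixed and $z$ runs over an interval $[-Z,Z]$. On $[0,Z]$ the function $r(z)$ satisfies $0\le r'\le1$ and $0\le r(z)-z\le|q|$. Hence $\int_0^Zc(g_{r(z)})\,dz$ differs by at most $\int_0^Z(1-r')\,dz\le|q|$ from $\int_{r(0)}^{r(Z)}c(g_r)\,dr$. The latter differs by at most $2|q|$ from $\int_0^Zc(g_z)\,dz$. This proves \eqref{half}.

Now let $[\phi]_\alpha=1$ and let $\phi=\sum\phi_n$ be the Fourier expansion along $K$. Averaging $\|\phi\circ k_\theta-\phi\|_2^2$ over $\theta\in[0,2/N]$ gives $\sum_{|n|>N}\|\phi_n\|_2^2\le CN^{-2\alpha}$. By \eqref{half} and the Cauchy--Schwarz inequality, the left side of \eqref{quarter} is at most $C(N^{-\alpha}+N\|g-I\|^{1/2})$ for every $N\ge1$. Take $N=\|g-I\|^{-1/4}$.
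\end{proof}

\subsection{Random walks}\label{walk}

Let $\nu$ be a probability measure on $G$. Put $Pf(x)=\int f(gx)\,d\nu(g)$ and $P^*f(x)=\int f(g^{-1}x)\,d\nu(g)$, and assume that
\begin{equation}\label{L4}
\|Pf\|_4\le\tfrac14\|f\|_4,\qquad\|P^*f\|_4\le\tfrac14\|f\|_4\qquad\text{whenever }m(f)=0.
\end{equation}
On $G^\Z\times X$ with the measure $\nu^\Z\times m$ consider the automorphism $F(\omega,x)=(\sigma\omega,\omega_0x)$, where $\sigma$ is the left shift. Let $x_j$ be the second coordinate of $F^j(\omega,x)$. Each $x_j$ has law $m$ and is independent of $\omega$. For $k\ge1$, let $\mathcal F_k$ be the $\sigma$-algebra generated by $x_0,\omega_{-k},\dots,\omega_{k-1}$. For a bounded function $\Psi$ of mean zero put
$$\Psi_0=0,\qquad\Psi_k=\E(\Psi\,|\,\mathcal F_k),\qquad
p_n(\Psi)=\log\E\exp\sum_{i=0}^{n-1}\Psi\circ F^i .$$

\begin{lemma}\label{gauss}
Let $0<\kappa<1$, $|\Psi|\le1$, $\E\Psi=0$, and $\|\Psi-\Psi_k\|_2\le\kappa^k$ for all $k$. There are $s_0,C>0$, depending only on $\kappa$, such that
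$$p_n(s\Psi)\le Cs^2n\qquad\text{for }|s|\le s_0,\ n\ge1.$$
If in addition $\liminf_n\frac1n\E\big(\sum_{i=0}^{n-1}\Psi\circ F^i\big)^2>0$, then for some $c>0$ and all small $s$ we have $\max_\pm\limsup_n\frac1np_n(\pm s\Psi)\ge cs^2$.
\end{lemma}

\begin{proof}
Since $\Psi$ may be replaced by $-\Psi$, let $0<s\le1/100$. Consider the cone
$$\mathcal C=\{f>0:\ \|f-m(f)\|_4\le20s\,m(f)\}.$$
If $f\in\mathcal C$ and $e^{-s}Pf\le f'\le e^sPf$, then $f'\in\mathcal C$. Indeed, let $m(f)=1$. Then $\|Pf-1\|_4\le5s$ and $\|f'-Pf\|_4\le2s$, so that
$$\|f'-m(f')\|_4\le14s\le20s(1-7s)\le20s\,m(f').$$
The same holds with $P^*$ in place of $P$.

Let $k\ge1$, let $\Xi$ be $\mathcal F_k$-measurable with $|\Xi|\le1$, and fix $0\le j<n$. Write
$$\exp\Big(s\sum_{i=0}^{n-1}\Xi\circ F^i\Big)=W_-\,w\,W_+,$$
where the three factors collect the terms with $i\le j-2k$, $|i-j|<2k$ and $i\ge j+2k$. Thus $e^{-b}\le w\le e^b$ with $b=4ks$. The factor $W_-$ is a function of $x_{j-k}$ and $(\omega_l)_{l<j-k}$, and $W_+$ is a function of $x_{j+k}$ and $(\omega_l)_{l\ge j+k}$. Therefore
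$$\E(W_-W_+\,|\,F^{-j}\mathcal F_k)=f_-(x_{j-k})f_+(x_{j+k}),\qquad m(f_\pm)=\E W_\pm .$$
Here $f_+$ is one of the functions
$$f_N(x)=\E\Big(\exp\Big(s\sum_{i=k}^{k+N-1}\Xi\circ F^i\Big)\,\Big|\,x_0=x\Big).$$
We have $f_0=1$, and omitting the term $i=k$ shows that $e^{-s}Pf_N\le f_{N+1}\le e^sPf_N$. Hence $f_+\in\mathcal C$. Reversing time and using $P^*$, we get $f_-\in\mathcal C$.

Put $Z=\E W_-\,\E W_+$ and $H=Z^{-1}f_-(x_{j-k})f_+(x_{j+k})$. By H\"older's inequality, $\|H-1\|_2\le40s+400s^2\le44s$. Consequently
\begin{equation}\label{lower}
\E(W_-wW_+)\ge e^{-b}(1-44s)Z.
\end{equation}
If $\Delta$ is $\mathcal F_k$-measurable and has mean zero, then writing $w=1+(w-1)$ we also get
\begin{equation}\label{upper}
\big|\E\big((\Delta\circ F^j)\,W_-wW_+\big)\big|\le Z\|\Delta\|_2\big(44s+2(e^b-1)\big)\le13\,be^bZ\|\Delta\|_2 .
\end{equation}

Take $\Delta=\Psi_k-\Psi_{k-1}$ and $\Xi=\Psi_{k-1}+t\Delta$, $0\le t\le1$; note that $\|\Delta\|_2\le\kappa^{k-1}$. The derivative of $p_n(s\Xi)$ in $t$ is $s$ times the sum over $j$ of the ratios of the expectations in \eqref{upper} and \eqref{lower}. So
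$$|p_n(s\Psi_k)-p_n(s\Psi_{k-1})|\le104\,ns^2\,ke^{8ks}\kappa^{k-1}.$$
Choose $s_0\le1/100$ with $e^{8s_0}\le\kappa^{-1/4}$. For fixed $n$ we have $p_n(s\Psi_k)\to p_n(s\Psi)$ as $k\to\infty$. Summation gives
\begin{equation}\label{tail}
|p_n(s\Psi)-p_n(s\Psi_k)|\le Cns^2\kappa^{k/2},\qquad k\ge0,\ s\le s_0.
\end{equation}
The case $k=0$ is the first assertion.

For the second, apply \eqref{lower} to a sum of $n+n'$ terms, with $j=n$ and $\Xi=\Psi_k$. This gives
\begin{equation}\label{super}
p_{n+n'}(s\Psi_k)\ge p_n(s\Psi_k)+p_{n'}(s\Psi_k)-100ks.
\end{equation}
Let $N=\lceil s^{-2}\rceil$. As $\cosh y\ge1+y^2/2$, the variance hypothesis gives $c_0>0$ such that for each small $s$, after a possible change of the sign of $\Psi$, we have $p_N(s\Psi)\ge c_0$. By \eqref{tail} and \eqref{super}, for all $l\ge1$,
$$\frac{p_{lN}(s\Psi)}{lN}\ge\frac{c_0-100ks}N-2Cs^2\kappa^{k/2}.$$
Fix $k$ with $2C\kappa^{k/2}\le c_0/4$. For small $s$ the right side is at least $c_0s^2/4$.
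\end{proof}

\subsection{Positive matrices. Proof of (a) and (b)}\label{ab}

Let $\nu_0$ be normalized Haar measure on a compact subset of $G$ that has non-empty interior and consists of matrices with all entries at least $1$. Its averaging operator $P_0$ has norm less than $1$ on $L^2_0$. Otherwise there would be unit vectors $f_n\in L_0^2$ with
$$\iint\|f_n\circ g-f_n\circ g'\|_2^2\,d\nu_0(g)\,d\nu_0(g')=2-2\|P_0f_n\|_2^2\to0 .$$
After passing to a subsequence, the Borel subgroup $\{g:\|f_n\circ g-f_n\|_2\to0\}$ would have positive Haar measure, and so would equal $G$. Then $\|A_tf_n-f_n\|_2\to0$ for every $t$, contradicting the decay of $A_t$ on $L^2_0$. By Riesz--Thorin interpolation between $L^2$ and $L^\infty$, a sufficiently high convolution power $\nu$ of $\nu_0$ satisfies \eqref{L4}.

The matrices in ${\rm supp}\,\nu$ uniformly contract the Hilbert metric of the quadrant $\R_+\times\R_+$, and their inverses do the same for $\R_-\times\R_+$. So for $\omega\in({\rm supp}\,\nu)^\Z$ the sets
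$$\bigcap_n\omega_{-1}\cdots\omega_{-n}(\R_+\times\R_+),\qquad
\bigcap_n\omega_0^{-1}\cdots\omega_n^{-1}(\R_-\times\R_+)$$
are rays. Choose vectors $e^+(\omega)$ and $e^-(\omega)$ on them so that the coordinates of $e^+$ add up to $1$ and the matrix with columns $e^+,e^-$ lies in $G$. Call this matrix $\gamma(\omega)^{-1}$. Then $\omega_0e^+(\omega)=e^{\tau(\omega)}e^+(\sigma\omega)$ with $\tau\ge\log2$, and
$$\gamma(\sigma\omega)\,\omega_0=g_{\tau(\omega)}\gamma(\omega).$$
The functions $\gamma$ and $\tau$ are bounded. If $\omega_i=\omega_i'$ for $-k\le i<k$, their values at $\omega$ and $\omega'$ differ by an amount exponentially small in $k$.

Let $m(\phi)=0$, $\psi=S_1\phi$ and $\Psi(\omega,x)=(S_{\tau(\omega)}\psi)(\gamma(\omega)x)$. Then $\E\Psi=0$. By \eqref{quarter} there are $C_1$ and $\kappa<1$, independent of $\phi$, such that $|\Psi|\le C_1[\phi]_\alpha$ and
$$\|\Psi(\omega,\cdot)-\Psi(\omega',\cdot)\|_2\le C_1[\phi]_\alpha\kappa^k$$
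for $\omega,\omega'$ as above. Thus Lemma \ref{gauss} applies to $\Psi/(C_1[\phi]_\alpha)$. With $\tau_n=\sum_{i=0}^{n-1}\tau\circ\sigma^i$ we have
\begin{equation}\label{sum}
\sum_{i=0}^{n-1}\Psi(F^i(\omega,x))=(S_{\tau_n(\omega)}\psi)(\gamma(\omega)x).
\end{equation}
Put $Z(t)=m(e^{S_t\phi})$; by Jensen's inequality $Z\ge1$. Since $m$ is $G$-invariant and $|S_t\psi-S_t\phi|\le2\sup|\phi|$, we get $p_n(\Psi)=\log\E Z(\tau_n)+O(1)$. The function $\log Z$ is Lipschitz, and $\tau_n/n\to\E\tau$ in probability. It follows that
\begin{equation}\label{compare}
\Lambda(\phi)\,\E\tau\le\limsup_n\frac{p_n(\Psi)}n\le\Lambda(\phi)\max\tau .
\end{equation}
Lemma \ref{gauss} now gives $\Lambda(\phi)\le C[\phi]_\alpha^2$ when $C_1[\phi]_\alpha\le s_0$. In the opposite case such a bound follows from $\Lambda(\phi)\le\sup|\phi|$. Subtracting the mean from a general $\phi$, we obtain (a).

By \eqref{sum}, \eqref{compare} and the second assertion of Lemma \ref{gauss}, for (b) it suffices to show that
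$$\lim_{t\to\infty}\frac1t\|S_t\phi\|_2^2=\int_\R\langle A_t\phi,\phi\rangle\,dt$$
is positive. This is the integral of $\int_\R\varphi_z(t)\,dt$ against the spectral measure of $\phi$, whose support does not contain $z=1$. For fixed $\theta$, a shift in $t$ turns the bracket in \eqref{spher} into $|\sin2\theta|\cosh2t$. The double integral therefore splits into two beta integrals, and
$$\int_\R\varphi_z(t)\,dt=\frac{\Gamma(\frac{1+z}4)\Gamma(\frac{1-z}4)}{2\,\Gamma(\frac{3+z}4)\Gamma(\frac{3-z}4)}.$$
This is positive for $z\in[0,1)\cup i\R$, which proves (b).

\subsection{Small sets. Proof of (c)}\label{small}

Fix $\beta\in(0,1)$ and $\ell\ge1$. Put $w=\exp(\beta\ell\,\one_{BE})$ and
$$Qf(x)=e^{-2\ell}\int_{\|g\|\le e^{\ell+2}}f(gx)\,dg .$$
In polar coordinates, $Q={\rm const}\cdot e^{-2\ell}\int_0^{\ell+2}A_t\sinh2t\,dt$. Hence $\|Q\|\le C$ and, by \eqref{ess}, $\|Q(1-\Pi_\beta)\|\le C_\beta e^{-\beta\ell}$, with constants independent of $\ell$. Regarding functions as multiplication operators, we get
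\begin{equation}\label{wQ}
\|wQ\|\le\|Q\|+e^{\beta\ell}\|\one_{BE}Q\|\le C_\beta+Ce^{\beta\ell}\|\one_{BE}\Pi_\beta\|.
\end{equation}

Since $\exp(\beta\ell\,\one_E(x))\le w(bx)$ for all $b\in B$,
$$m\Big(\exp\Big(\beta\ell\sum_{j=0}^{n-1}\one_E\circ g_{j\ell}\Big)\Big)\le
|B|^{-n-1}\int_{B^{n+1}}\int_X\prod_{j=0}^{n-1}w(b_jg_{j\ell}x)\,dm(x)\,db_0\dots db_n .$$
Pass to the variables $y=b_0x$, $b_0$ and $\gamma_j=b_jg_\ell b_{j-1}^{-1}$, $1\le j\le n$. This change preserves the measure, $\|\gamma_j\|\le e^{\ell+2}$, and $b_jg_{j\ell}x=\gamma_j\cdots\gamma_1y$. In particular the integrand no longer depends on $b_0$.

For given $\gamma_1,\dots,\gamma_n$, the variable $b_0\in B$ must satisfy $\gamma_n\cdots\gamma_1b_0g_{-n\ell}=b_n\in B$. If $b_0$ and $b_0'$ both do, then $g=b_0^{-1}b_0'$ and $g_{n\ell}\,g\,g_{-n\ell}$ have norm at most $e^2$, so the upper right entry of $g$ is at most $e^{2-2n\ell}$ in modulus. This entry is a function without critical points on $G$. Hence the admissible $b_0$ have Haar measure at most $Ce^{-2n\ell}$, and the right side above is at most
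$$C|B|^{-n}\,m\big((wQ)^n1\big)\le C\big(\|wQ\|/|B|\big)^n .$$

As $\Pi_\beta$ has finite rank, there is $\eta=\eta(\beta,\ell)$ such that the last term of \eqref{wQ} is at most $1$ when $m(BE)\le\eta$. For such $E$, \eqref{discr} gives
$$\Lambda(\one_E)\le1-\beta+\Lambda(\beta\one_E)\le1-\beta+\frac1\ell\log\frac{C_\beta+1}{|B|}.$$
To obtain (c), take $\beta$ close to $1$ and then $\ell$ large.

\subsection{Absolute continuity. Proof of (d)}\label{ac}

Let $\mu$ and $\delta$ be as in (d). By approximation from below, \eqref{defect} holds also for indicators of open sets.

\begin{lemma}\label{transv}
There is a Borel function $W:X\to[1,\infty]$ such that

{\rm(1)} $W(gx)\le\|g\|^3W(x)$ for all $g$ and $x$;

{\rm(2)} $\int_Dg_*\mu\,dg\le C_D\,Wm$ for every compact $D\subset G$;

{\rm(3)} $t^{-1}\log W(g_{-t}x)\to0$ as $t\to\infty$, for $\mu$-almost every $x$.
\end{lemma}

\begin{proof}
We first show that $\mu(N)=0$ for every $G$-invariant Borel set $N$ with $m(N)=0$. Let $L\subset N$ be compact and let $\varepsilon,\eta$ be as in (c). Take an open set $O\supset BL$ with $m(O)\le\eta$. The set $E=\{x:Bx\subset O\}$ is open and contains $L$, so $\mu(L)\le\delta+\varepsilon$. Thus $\mu(N)\le\delta<1$, and $\mu(N)=0$ by ergodicity.

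If $m(N_0)=0$, the set of $x$ for which $\{g:gx\in N_0\}$ has positive Haar measure is $G$-invariant and $m$-null, hence $\mu$-null. Therefore $\int_Bg_*\mu\,dg=W_0m$ for some Borel function $W_0\ge0$ in $L^1(m)$. Put
$$W(x)=1+\int_G\|g\|^{-3}W_0(gx)\,dg .$$
Property (1) is immediate, and (2) follows from
$$|B|\int_Dg_*\mu\,dg\le\int_{DB}g_*(W_0m)\,dg .$$
Since $\|g\|^{-3}$ is integrable on $G$, we have $W\in L^1(m)$. So the $G$-invariant set $\{W=\infty\}$ is null for $m$ and hence for $\mu$. By (1), $\log W$ has bounded increments along the flow. The limit in (3) therefore exists almost everywhere by the ergodic theorem. It is zero because it is zero in measure.
\end{proof}

Let $\rho_r$ be the law of $\check u_ag_tu_b$, where $(a,t,b)$ is uniform in $[-r,r]^3$. For a measure $\mu_0$ on $X$ write $\rho_r*\mu_0=\int g_*\mu_0\,d\rho_r(g)$.

\begin{lemma}\label{frost}
There are a non-zero measure $\mu_0\le\mu$ and numbers $\beta<1$ and $C$ such that $\rho_r*\mu_0\le Cr^{-\beta}m$ for all $r=2^{-k}$, $k\ge1$.
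\end{lemma}

\begin{proof}
Let $\ell=\frac12\log2$ and $T=g_\ell$, so that $Tu_s=u_{2s}T$. Let $x$ have law $\mu$ and, independently, let $i_j\in\{0,1\}$, $j\in\Z$, be fair coin tosses. Put
$$s_j=\sum_{l\ge0}2^{-l-1}i_{j+l},\qquad y_j=u_{-s_j}T^jx .$$
The process $(i_j,y_j)$ is stationary, $y_{j+1}=a_{i_j}y_j$ with $a_i=u_iT$, and $y_n$ is independent of $(i_j)_{j<n}$. Let $\mu^+=\int_0^1(u_{-s})_*\mu\,ds$ be the law of $y_0$, and let $p_i(y)=\mathbb P(i_0=i\,|\,y_0=y)$. The independence just noted gives $\frac12(a_i^{-1})_*\mu^+=p_i\mu^+$. It also shows that the law of $y_0$ on the event $(i_0,\dots,i_{n-1})=w$ is $2^{-n}(a_{w_0}^{-1}\cdots a_{w_{n-1}}^{-1})_*\mu^+$. By induction,
\begin{equation}\label{chain}
\mathbb P\big((i_0,\dots,i_{n-1})=w\,\big|\,y_0=y\big)=\prod_{j=0}^{n-1}p_{w_j}(a_{w_{j-1}}\cdots a_{w_0}y).
\end{equation}

We claim that the Furstenberg entropy of this chain satisfies
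\begin{equation}\label{furst}
\E\log\big(2p_{i_0}(y_0)\big)\le\ell\delta .
\end{equation}
(The integrand is integrable, since $0\le-\E\log p_{i_0}(y_0)\le\log2$.) Let $q_0,q_1$ be continuous positive functions, bounded away from zero, with $q_0+q_1=1$. The function
$$\psi(x)=\int_0^1\log\big(2q_{\lfloor2s\rfloor}(u_{-s}x)\big)\,ds$$
is bounded and continuous, and $\psi(T^jx)$ is the mean of $\log(2q_{i_j}(y_j))$ over the coins. Give $x$ the law $m$ for a moment. Then $y_0$ is independent of all the coins. Jensen's inequality, followed by summation over $i_{n-1},\dots,i_0$ in turn, gives
$$m\Big(\exp\sum_{j=0}^{n-1}\psi\circ T^j\Big)\le\E\prod_{j=0}^{n-1}2q_{i_j}(y_j)=1 .$$
By \eqref{discr}, $\Lambda(\psi/\ell)\le0$, so $\mu(\psi)\le\ell\delta$ by \eqref{defect}. Letting $q_i$ converge $\mu^+$-almost everywhere to $(1-2\varepsilon)p_i+\varepsilon$, with values in $[\varepsilon,1-\varepsilon]$, and then letting $\varepsilon\to0$, we get \eqref{furst}.

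Now put $\varepsilon=(1-\delta)/3$. By \eqref{furst} and the ergodic theorem, the limit of $\frac1{2k}\sum_{j=-k}^{k-1}\log(2p_{i_j}(y_j))$ is at most $\ell\delta$ with positive probability. In view of Lemma \ref{transv}, for large $C_0$ the event
\begin{equation}\label{good}
\prod_{j=-k}^{k-1}2p_{i_j}(y_j)\le C_02^{(\delta+\varepsilon)k}\quad\text{and}\quad W(y_{-k})\le C_02^{\varepsilon k}\qquad\text{for all }k\ge1
\end{equation}
has positive probability. Let $\mu_0\le\mu$ be the law of $x$ restricted to this event.

Fix $r=2^{-k}$. Let $w=(i_{-k},\dots,i_{k-1})$, and let $t_w\in r^2\Z\cap[0,1)$ be the number with binary digits $w$. Then $s_{-k}=t_w+r^2s_k$ and $x=T^ku_{s_{-k}}y_{-k}$, so
$$\check u_ag_tu_b\,x=T^k\,\check u_{a/r}\,g_t\,u_{t_w+r^2s_k+rb}\,y_{-k}.$$
For a Borel function $f\ge0$, let $\tilde f(y)$ be the mean of $f(T^k\check u_ag_ty)$ over $|a|\le1$, $|t|\le r$. We obtain
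$$\int f(gx)\,d\rho_r(g)\le\frac1{2r^2}\int_{t_w-r^2}^{t_w+2r^2}\tilde f(u_by_{-k})\,db .$$
The right side depends only on $(w,y_{-k})$, and so does the $k$th condition in \eqref{good}. By \eqref{chain}, that condition says that $w$ has conditional probability at most $C_0r^{2-\delta-\varepsilon}$ given $y_{-k}$, and that $y_{-k}$ lies in $Y=\{W\le C_0r^{-\varepsilon}\}$. The intervals $[t_w-r^2,t_w+2r^2)$ lie in $[-1,2]$ and cover each point at most three times. Summing over $w$, we get
$$(\rho_r*\mu_0)(f)\le\tfrac32C_0\,r^{-\delta-\varepsilon}\int_Y\int_{-1}^2\tilde f(u_by)\,db\,d\mu^+(y).$$

Write the double integral as $\zeta(f\circ T^k)$, which defines a measure $\zeta$. By Lemma \ref{transv}(1), $\zeta$ is carried by $\{W\le Cr^{-\varepsilon}\}$. By the invariance of $\mu$,
$$(\check u_ag_tu_{b-s})_*\mu=\int_0^1(\check u_a\,u_{e^{2t}(b-s)}\,g_{t'})_*\mu\,dt' ,$$
and $(a,b,t')\mapsto\check u_au_bg_{t'}$ is a diffeomorphism onto an open subset of $G$. So $\zeta\le C\int_Dg_*\mu\,dg$, where $C$ and the compact set $D$ do not depend on $k$. By Lemma \ref{transv}(2), $\zeta\le Cr^{-\varepsilon}m$. This proves the lemma with $\beta=\delta+2\varepsilon<1$.
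\end{proof}

We can now prove (d). Fix $n\in\Z$; the constants below may depend on $n$. Let $f\in C_c(X)$ be $K$-invariant and put $\psi=(S_1f)\circ g_n$. By \eqref{half},
$$\|\psi\circ g-\psi\|_2\le C\|g-I\|^{1/2}\|f\|_2 .$$
Let $r=2^{-k}$. If $g\in{\rm supp}\,\rho_r$ and $g'$ has law $\rho_{r/2}$, then the law of $g'g^{-1}$ is at most $C\lambda_r$, where $\lambda_r$ is normalized Haar measure on $\{g'':\|g''-I\|\le Cr\}$. By Lemma \ref{frost}, the density of $\rho_r*\mu_0$ has $L^2$ norm at most $Cr^{-\beta/2}$. Hence
\begin{align*}
|(\rho_{r/2}*\mu_0)(\psi)-(\rho_r*\mu_0)(\psi)|
&\le C\iint|\psi(gy)-\psi(y)|\,d\lambda_r(g)\,d(\rho_r*\mu_0)(y)\\
&\le Cr^{(1-\beta)/2}\|f\|_2 .
\end{align*}
Also $|(\rho_{1/2}*\mu_0)(\psi)|\le C\|f\|_2$, and $(\rho_r*\mu_0)(\psi)\to\mu_0(\psi)$ as $r\to0$. Summing over $k$ gives $|\mu_0(\psi)|\le C\|f\|_2$.

This means that the rotation average of $\mu^{(n)}=\int_n^{n+1}(g_t)_*\mu_0\,dt$ has a density in $L^2(m)$. Since $\mu$ is ergodic and $0\ne\mu_0\le\mu$, the ergodic theorem gives $\mu\ll\sum_n\mu^{(n)}$. Thus $\bar\mu\ll m$, and Theorem \ref{abstract} is proved.

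\section{Bowen sets in period coordinates}\label{bowen}

We return to $\M$. The stratum has a finite regular cover that is a manifold and carries the action of $G$ (see \cite[Section 2]{SY}). In this section and in the proofs of Propositions \ref{varup} and \ref{varlow} we work on this cover without changing notation: $\M$ is replaced by its full preimage, functions are pulled back, and measures are lifted so as to be invariant under the deck group. This changes neither $\Lambda$ nor densities with respect to $m$. It does not change entropy either, the extension being finite-to-one. The lift of $m$ need not be ergodic, but its ergodicity will not be used.

The tangent space to the cone over the stratum at a surface $x=(M,\omega)$ with zero set $\Sigma$ is $H^1(M,\Sigma;\mathbb C)$. A marking of $x$ identifies these spaces near $x$ and along its orbit, and the flow acts on vectors by
$$g_t(a+ib)=e^ta+ie^{-t}b,\qquad a,b\in H^1(M,\Sigma;\R).$$
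Let $\tilde m$ be the image of $r^{2d-1}dr\times m$ under $(r,x)\mapsto rx$. The precise description of $m$ is as follows (\cite{EM}; see also \cite[Theorem 1.2]{SY}). Every point has a period chart in which $\tilde m$ is a finite sum of measures $\lambda\times\lambda$ on $V+iV$. Here the $V$ are distinct $d$-dimensional subspaces of $H^1(M,\Sigma;\R)$ and $\lambda$ is a Lebesgue measure on $V$. We call $(V,\lambda)$ a \emph{sheet at} $y$ if $y\in V+iV$. The sheets at $y$ are determined by the germ of $\tilde m$ at $y$. Since $g_t$ preserves $\tilde m$ and each $\lambda\times\lambda$, the sheets at $y$ and at $g_ty$ are the same.

We use the norm of Avila, Gou\"ezel and Yoccoz,
$$\|v\|_x=\sup_\gamma\frac{|v(\gamma)|}{|\int_\gamma\omega|},$$
where $\gamma$ runs over the saddle connections of $x$. It depends continuously on $x$ \cite[Section 2.2.2]{AGY}. The surfaces $x$ and $g_tx$ have the same saddle connections, with lengths that differ by a factor of at most $e^{|t|}$. Hence $\|e^ta\|_{g_tx}$ is non-decreasing in $t$, $\|e^{-t}b\|_{g_tx}$ is non-increasing in $t$, and
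\begin{equation}\label{lip}
\|g_tv\|_{g_tx}\le e^{2|t|}\|v\|_x .
\end{equation}

Let $x+v$ be the endpoint of the straight segment issuing from $x$ with velocity $v$, when this segment exists. Then $g_t(x+v)=g_tx+g_tv$. Put $U(x,\varepsilon)=\{x+v:\|v\|_x\le\varepsilon\}$. Given a compact set $L\subset\M$, choose $\varepsilon_L\in(0,1)$ so small that the following holds for every $x\in L$. The set $U(x,2\varepsilon_L)$ is defined and lies in one of a fixed finite family of relatively compact charts of the above kind, and the norms at its points differ from $\|\cdot\|_x$ by a factor of at most $2$.

For $t\ge0$, $x\in L\cap g_{-t}L$ and $\varepsilon\le\varepsilon_L$ define the \emph{Bowen set}
$$R(x,t,\varepsilon)=\{x+a+ib:\ \|e^ta\|_{g_tx}\le\varepsilon,\ \|b\|_x\le\varepsilon\}.$$
The monotonicity above shows that
\begin{equation}\label{close}
g_sR(x,t,\varepsilon)\subset U(g_sx,2\varepsilon)\qquad\text{if }0\le s\le t\text{ and }g_sx\in L .
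\end{equation}

\begin{lemma}\label{volume}
There is $C=C(L,\varepsilon)$ such that
$$C^{-1}e^{-dt}\le\tilde m(R(x,t,\varepsilon))\le Ce^{-dt}.$$
\end{lemma}

\begin{proof}
For a sheet $(V,\lambda)$ at $y$, put ${\rm vol}(y)=\lambda\{a\in V:\|a\|_y\le1\}$. These numbers are bounded away from $0$ and $\infty$ when $y$ ranges over a compact set, because such a set is covered by finitely many charts with finitely many sheets each.

A sheet at $x$ contributes exactly $\varepsilon^{2d}e^{-dt}\,{\rm vol}(x)\,{\rm vol}(g_tx)$ to the measure of $R=R(x,t,\varepsilon)$. This gives the lower bound. Conversely, $R$ lies in one chart. Suppose that a sheet of this chart meets $R$ at a point $y$. By \eqref{close}, $y$ and $g_ty$ lie in a fixed compact set, and the part of $R$ in this sheet is contained in
$$\{y+a+ib:\ a,b\in V,\ \|e^ta\|_{g_ty}\le4\varepsilon,\ \|b\|_y\le4\varepsilon\}.$$
So the sheet contributes at most $(4\varepsilon)^{2d}e^{-dt}\,{\rm vol}(y)\,{\rm vol}(g_ty)$. The number of sheets is bounded.
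\end{proof}

\section{Entropy and volume. Completion of the proof of Theorem \ref{main}}\label{entropy}

From now on $T=g_1$, and $\mathcal P^n=\bigvee_{j=0}^{n-1}T^{-j}\mathcal P$ for a partition $\mathcal P$. The first proposition is a large deviation lower bound of the type proved by Young \cite{Y}. Its proof follows Katok \cite{Kat}.

\begin{proposition}\label{varup}
For every invariant measure $\mu$ on $\M$ and every bounded continuous function $\phi$,
$$h(\mu)+\mu(\phi)\le d+\Lambda(\phi).$$
\end{proposition}

\begin{proof}
Extend $\phi$ to $\R_+\M$ as a function constant on rays, and put $\psi=S_1\phi$. By the ergodic decomposition, it suffices to prove that $h+\mu(\psi)\le d+\Lambda(\phi)$ when $\mu$ is invariant and ergodic under $T$ and $h=h_\mu(T,\mathcal P)$ for a finite Borel partition $\mathcal P=\{P_i\}$.

Let $\eta>0$ be small. Choose compact sets $L_i\subset P_i$ whose union $L$ has $\mu(L)>1-\eta$. Choose $\varepsilon\le\varepsilon_L$ so small that $U(x,2\varepsilon)$ and $U(x',2\varepsilon)$ are disjoint whenever $x$ and $x'$ lie in different $L_i$. We also require that for $x\in L$, every $y\in U(x,2\varepsilon)\cap\R_+\M$ lies in $[\frac12,2]\M$ and satisfies $|\psi(y)-\psi(x)|\le\eta$.

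Let $Y_n$ be the set of $x\in L\cap T^{-n}L$ such that $T^jx\notin L$ for at most $\eta n$ indices $j\in[0,n)$ and
$$S_n\phi(x)\ge n(\mu(\psi)-\eta),\qquad\mu(\mathcal P^n(x))\le e^{-n(h-\eta)}.$$
By the theorems of Birkhoff and of Shannon, McMillan and Breiman, $\mu(Y_n)\ge\frac12$ for large $n$. So the points of $Y_n$ have at least $\frac12e^{n(h-\eta)}$ different $\mathcal P$-names of length $n$. At most $e^{n\eta'}$ names differ from a given one in no more than $2\eta n$ places, where $\eta'\to0$ as $\eta\to0$. Hence there is a set $Y_n'\subset Y_n$ of at least $\frac12e^{n(h-\eta-\eta')}$ points whose names differ pairwise in more than $2\eta n$ places.

For distinct $x,x'\in Y_n'$ there is then an index $j$ such that $T^jx$ and $T^jx'$ lie in different $L_i$. By \eqref{close}, the sets $R(x,n,\varepsilon)$, $x\in Y_n'$, are disjoint. Their intersections with $\R_+\M$ lie in $[\frac12,2]\M$, and on these intersections $S_n\phi\ge n(\mu(\psi)-2\eta-2\eta\sup|\phi|)$. Integrating $e^{S_n\phi}$ against $\tilde m$ and using Lemma \ref{volume}, we get
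$$m(e^{S_n\phi})\ge C^{-1}\exp\big(n(h+\mu(\psi)-d-3\eta-\eta'-2\eta\sup|\phi|)\big),$$
with $C$ independent of $n$. Let $n\to\infty$ and then $\eta\to0$.
\end{proof}

The second proposition goes in the opposite direction. It combines Ma\~n\'e's partitions adapted to return times \cite{Ma} with Misiurewicz's proof of the variational principle. For a probability measure $\nu\ll m$ write $D(\nu)=\int\log\frac{d\nu}{dm}\,d\nu$.

\begin{proposition}\label{varlow}
Let $n\to\infty$ along a sequence of integers, and let $\nu_n$ be probability measures on $\M$ with $D(\nu_n)\le\delta n$. Suppose that the measures $\mu_n=\frac1n\int_0^n(g_t)_*\nu_n\,dt$ converge vaguely to $(1-\xi)\mu$, where $0\le\xi<1$ and $\mu$ is a probability measure. Then $\mu$ is invariant and
$$h(\mu)\ge d-\delta-9d\,\xi .$$
\end{proposition}

\begin{proof}
Invariance is clear. Replace $\nu_n$ by $\int_0^1(g_t)_*\nu_n\,dt$. By convexity this does not increase $D(\nu_n)$, and now $\mu_n=\frac1n\sum_{j=0}^{n-1}T^j_*\nu_n$. The map $T$ extends to a homeomorphism of the one-point compactification of $\M$. There $\mu_n$ converges weakly to the measure $\mu_*$ that equals $(1-\xi)\mu$ on $\M$ and has mass $\xi$ at infinity. Note that $h_{\mu_*}(T)=(1-\xi)h(\mu)\le h(\mu)$.

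Let $L\subset\M$ be compact with $\mu(\partial L)=0$, and let $\varepsilon=\varepsilon_L/2$. The set $L$ is covered by finitely many compact pieces of manifolds of dimension $2d-1$. Hence there is $C_L\ge1$ such that for every $k\ge1$, $L$ has a partition $\mathcal Q_k$ into at most $C_Le^{4dk}$ sets with $\mu$-null boundaries, with $y\in U(x,\varepsilon e^{-2k})$ whenever $x$ and $y$ lie in the same set.

Fix $k_0\ge1$ and let $\mathcal Q=\mathcal Q_{k_0}\cup\{L^c\}$. An atom of $\mathcal Q^n$ determines the times $j_1<\dots<j_p$ in $[0,n)$ at which its points visit $L$. Refine $\mathcal Q^n$ to a partition $\mathcal R_n$ by recording, for each gap $k=j_{l+1}-j_l>k_0$, the element of $\mathcal Q_k$ that contains $T^{j_l}x$. There are at most $n/k_0$ such gaps, and their total length is at most $2(n-p)$. The $\nu_n$-mean of $p$ is $n\mu_n(L)$. Therefore
\begin{equation}\label{Hup}
H_{\nu_n}(\mathcal R_n)\le H_{\nu_n}(\mathcal Q^n)+\frac n{k_0}\log C_L+8d\,n\,\mu_n(L^c).
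\end{equation}

Let $x$ and $y$ lie in an atom $A$ of $\mathcal R_n$ with $p\ge1$. Then $T^{j_l}y=T^{j_l}x+v_l$, where $v_l$ has norm at most $\varepsilon$ at $T^{j_l}x$. For $l<p$ this norm is at most $\varepsilon e^{-2(j_{l+1}-j_l)}$. By \eqref{lip} and the injectivity of the charts, $v_{l+1}=g_{j_{l+1}-j_l}v_l$. So with $x'=T^{j_1}x$ and $t=j_p-j_1$ we have $\|v_1\|_{x'}\le\varepsilon$ and $\|g_tv_1\|_{g_tx'}\le\varepsilon$. The class $[\omega]$ of the differential has norm $1$ at every point, and $r(x'+v_1)=x'+((r-1)[\omega]+rv_1)$. It follows that
$$[1-\varepsilon,1]\,T^{j_1}A\subset R(x',t,2\varepsilon).$$
Since $t\ge p-1$, Lemma \ref{volume} gives $m(A)\le Ce^{-dp}$. For $p=0$ this bound is trivial. By Jensen's inequality, $\sum_A\nu_n(A)\log\frac{\nu_n(A)}{m(A)}\le D(\nu_n)$, and so
\begin{equation}\label{Hlow}
H_{\nu_n}(\mathcal R_n)\ge d\,n\,\mu_n(L)-\delta n-\log C .
\end{equation}

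The finite partition $\mathcal Q$ has $\mu_*$-null boundaries. Hence $h_{\mu_*}(T)\ge\limsup\frac1nH_{\nu_n}(\mathcal Q^n)$ by Misiurewicz's argument \cite[proof of Theorem 8.6]{W}. With \eqref{Hup} and \eqref{Hlow} this gives
$$h_{\mu_*}(T)\ge d-\delta-9d\,\mu_*(L^c)-\frac1{k_0}\log C_L .$$
Let $k_0\to\infty$, and then let $L$ exhaust $\M$.
\end{proof}

\noindent{\bf End of the proof of Theorem \ref{main}.}
We go back from the cover to $\M$ itself, where Theorem \ref{abstract} applies. Proposition \ref{varup} with $\phi=0$ gives $h(\mu)\le d$. Proposition \ref{varlow} with $\nu_n=m$ gives $h(m)\ge d$.

By Proposition \ref{varup}, every invariant $\mu$ satisfies the inequality \eqref{defect} with $\delta=d-h(\mu)$. So (ii) follows from Theorem \ref{abstract}(d).

For (iii), let $\eta$ be given by Theorem \ref{abstract}(c), and take a compact set $L_0$ with $m(L_0)\ge1-\eta$. Put $L=BL_0$ and $E=\M\setminus L$. Then $E$ is open and $BE$ does not meet $L_0$. Hence $\Lambda(\one_E)\le\varepsilon$ and $\mu(E)\le\delta+\varepsilon$.

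We turn to (i). If $\phi$ is bounded and continuous with $[\phi]_\alpha<\infty$, then \eqref{defect} and Theorem \ref{abstract}(a) give $s(\mu(\phi)-m(\phi))\le\delta+Cs^2[\phi]_\alpha^2$ for all real $s$. Therefore
\begin{equation}\label{cont}
|\mu(\phi)-m(\phi)|\le2\sqrt{C\delta}\;[\phi]_\alpha .
\end{equation}
Now let $\phi$ be Borel with $\|\phi\|_{(\alpha)}\le1$. For a smooth probability density $\chi$ on $K$, write $\phi^\chi=\int_K(\phi\circ k)\,\chi(k)\,dk$. Choose continuous functions $\phi_j$ with $|\phi_j|\le\sup|\phi|$ that converge to $\phi$ in $L^2(m+\bar\mu)$. Then $\phi_j^\chi\to\phi^\chi$ in $L^1(m+\mu)$. Moreover, for $f=(\phi_j-\phi)^\chi$,
$$\|f\circ k_\theta-f\|_2\le C_\chi\min(1,|\theta|)\,\|\phi_j-\phi\|_2 ,$$
so $\limsup_j[\phi_j^\chi]_\alpha\le1$. By \eqref{cont}, $|\mu(\phi^\chi)-m(\phi^\chi)|\le2\sqrt{C\delta}$. As $\chi$ concentrates at the identity, $\phi^\chi\to\phi$ uniformly. This proves the first inequality in (i). Applied to $K$-invariant functions, it gives the bound on $\|\bar\mu-m\|$. If $\delta=0$, it gives $\mu(\phi^\chi)=m(\phi^\chi)$ for all $\phi\in C_c(\M)$ and all $\chi$, whence $\mu=m$.

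It remains to prove (iv). Take a non-zero $K$-invariant function $\phi\in C_c(\M)$ with $m(\phi)=0$ and $|\phi|\le1$. By Theorem \ref{abstract}(b), after a possible change of the sign of $\phi$, we have $\Lambda(s\phi)\ge cs^2$ for arbitrarily small $s>0$. Fix such an $s$ and put
$$Z_n(s)=m(e^{sS_n\phi}),\qquad\nu_n=Z_n(s)^{-1}e^{sS_n\phi}\,m ,$$
where $n$ runs over a sequence along which $\frac1n\log Z_n(s)\to\Lambda(s\phi)$. The function $\log Z_n$ is convex and non-negative and vanishes at $0$. Hence
$$\log Z_n(s)\le s\,\nu_n(S_n\phi)\le\log Z_n(2s).$$
By Theorem \ref{abstract}(a), for large $n$,
$$D(\nu_n)=s\,\nu_n(S_n\phi)-\log Z_n(s)\le C_2s^2n,$$
where $C_2$ does not depend on $s$. For the set $E$ from the proof of (iii), Jensen's inequality gives
$$\nu_n(S_n\one_E)\le D(\nu_n)+\log m(e^{S_n\one_E})\le(C_2s^2+\varepsilon+o(1))\,n .$$
Since $\varepsilon$ is arbitrary, a subsequence of the averages $\mu_n$ of Proposition \ref{varlow} converges vaguely to $(1-\xi)\mu$, where $\mu$ is a probability measure and $\xi\le C_2s^2<1$. That proposition yields
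$$d-h(\mu)\le(1+9d)\,C_2s^2 .$$
On the other hand, $(1-\xi)\mu(\phi)=\lim\frac1n\nu_n(S_n\phi)\ge\Lambda(s\phi)/s\ge cs$. As $\phi$ is $K$-invariant and has $m$-mean zero, $\|\bar\mu-m\|\ge cs$. Letting $s\to0$, we obtain the measures required in (iv). \qed

\end{document}
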